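\documentclass[11pt]{article}
\usepackage[centertags]{amsmath}
\usepackage{a4,amssymb,amsfonts,theorem}

\numberwithin{equation}{section}
\theorembodyfont{\slshape}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theorembodyfont{\rmfamily}
\newtheorem{Def}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newenvironment{pf}[1][Proof]{\par\noindent\textit{#1.}}{\hfill q.e.d.\par\medskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbf{S}}
\newcommand{\RP}{\mathbf{RP}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\Or}{\operatorname{O}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\hol}{\operatorname{hol}}
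\newcommand{\rot}{\operatorname{rot}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title{Rigidity of spherical cone-manifolds in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study spherical cone-manifolds of any dimension $n$ with cone-angles $\le\pi$. We show that the $L^2$-cohomology of the smooth part with coefficients in the flat bundle of infinitesimal isometries vanishes in all degrees $0<p<n$. For $n\ge3$ we prove that the cone-angles are local parameters, that they can all be increased to $\pi$, and that they determine the metric up to isometry once the combinatorial type is fixed. The combinatorial types are classified by finite subgroups of $\Or(n+1)$. Seifert fibered cone-manifolds need not be excluded, and the local results persist in a range of cone-angles symmetric about $\pi$.
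\end{abstract}

\section{Introduction}

A spherical cone-manifold of dimension $n$ is a closed pseudomanifold $C$ assembled from finitely many geodesic simplices of $\Sph^n$. The metric is smooth on an open dense subset $M$, and the singular locus $\Sigma=C\setminus M$ has codimension at least $2$. The codimension-$2$ stratum has finitely many components $R_1,\dots,R_N$, which we call \emph{ridges}. For $n=3$ these are the edges of the singular graph. Each ridge has a cone-angle $\alpha_i$ and a meridian $\mu_i$. We write $\CC_n$ for the class of spherical cone-$n$-manifolds with all cone-angles $\le\pi$. It contains the quotients of $\Sph^n$ by finite groups without reflections, and the doubles of non-obtuse simplices.

The rigidity theory of cone-manifolds is best developed in dimension $3$. Hodgson and Kerckhoff \cite{HK} proved local rigidity for hyperbolic cone-manifolds singular along a link. Weiss \cite{W1} allowed vertices and treated spherical structures as well. For cone-angles $\le\pi$ he proved that $H^1_{L^2}(M,\E)=0$, where $\E$ is the flat bundle of infinitesimal isometries, and he deduced that the cone-angles are local parameters. In \cite{W2} he obtained global rigidity, building on \cite{Koj} and \cite{BLP}. In the spherical case both rigidity theorems exclude Seifert fibered cone-manifolds; examples of these are studied in \cite{Kol}.

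The local hyperbolic theory was later extended to all cone-angles $<2\pi$ in \cite{MM}, \cite{Mon} and \cite{W3}. Schlenker's examples \cite{Sch} show that the spherical theory has no such extension. In higher dimensions, Cheeger \cite{Ch2} proved a vanishing theorem for positively curved polyhedral spaces with trivial coefficients. We know of no general rigidity theorem for spherical cone-manifolds of dimension $\ge4$.

In this article we carry out the spherical theory, local and global, in every dimension. We do not assume that $C$ is orientable, or that it is a manifold.

A \emph{combinatorial equivalence} $C\to C'$ is a simplicial isomorphism between geodesic triangulations which maps $\Sigma$ onto $\Sigma'$. We call $C$ \emph{moderate} if it is combinatorially equivalent to some $C^*\in\CC_n$ in such a way that corresponding cone-angles satisfy
$$
\alpha^*\le\alpha\le2\pi-\alpha^*.
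$$
Every member of $\CC_n$ is moderate. So are the structures with cone-angles beyond $\pi$ which Porti \cite{Por} found on two-bridge links; the symmetric range of angles is suggested by his examples. Our first result extends the spherical case of \cite[Thm.~1.1]{W1}.

\begin{thm}\label{vanishing}
Let $C$ be a moderate spherical cone-$n$-manifold, for instance one with cone-angles $\le\pi$. Then
$$
H^p_{L^2}(M,\E)=0\qquad\text{for }0<p<n.
$$
\end{thm}

Vanishing in degree $1$ gives uniqueness of deformations. Vanishing in degree $2$ gives their existence, for which \cite{HK} and \cite{W1} use $3$-dimensional topology. By a \emph{rotation} we mean an element of $\Or(n+1)$ whose fixed space has codimension $2$.

\begin{thm}[local rigidity]\label{local}
Let $n\ge3$ and let $C$ be moderate, with cone-angles $\alpha=(\alpha_1,\dots,\alpha_N)$. For $t\in\R^N$ near $\alpha$ there is a spherical cone-manifold structure $C_t$ on the triangulated pair $(C,\Sigma)$ with cone-angles $t$, such that $C_\alpha=C$. Its edge lengths and its holonomy $\rho_t:\pi_1M\to\Or(n+1)$ are analytic in $t$. Every representation close to $\rho_\alpha$ which sends the meridians to rotations has the form $g\rho_tg^{-1}$, with $g$ close to $1$ and a unique $t$ close to $\alpha$.
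\end{thm}

For cone-angles $\le\pi$, local rigidity holds even without fixing the topology.

\begin{thm}[compactness and stability]\label{stability}
For $v>0$ the members of $\CC_n$ of volume $\ge v$ form a compact set in the Gromov--Hausdorff topology. If $n\ge3$ and $X_k\in\CC_n$ converges to $C\in\CC_n$, then for large $k$ the space $X_k$ is isometric to $C_{t_k}$, where $t_k\to\alpha$.
\end{thm}

Our main result is the following.

\begin{thm}[global rigidity]\label{global}
Let $n\ge3$ and $C,C'\in\CC_n$. If a combinatorial equivalence $C\to C'$ preserves the cone-angles, then it maps ridges to ridges, and there is an isometry $C\to C'$ which induces the same bijection of ridges.
\end{thm}

Thus the structures of a given combinatorial type are parametrized by a set of angle vectors. We can also list the types.

\begin{thm}[classification]\label{classification}
Let $n\ge3$.
\begin{enumerate}
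\item For $C\in\CC_n$ let $A\subset(0,\pi]^N$ be the set of angle vectors realized by members of $\CC_n$ combinatorially equivalent to $C$. Then $A$ is open in $(0,\pi]^N$. If $\alpha\in A$ and $\alpha_i\le\beta_i\le\pi$ for all $i$, then $\beta\in A$. The volume is a monotone function on $A$, and the sets $\{\vol\ge v\}$, $v>0$, are compact.
\item The assignment $\Gamma\mapsto\Sph^n/\Gamma$ is a bijection from the conjugacy classes of finite subgroups of $\Or(n+1)$ which contain no reflections and no rotations of order $>2$ onto the combinatorial types in $\CC_n$.
\end{enumerate}
\end{thm}

The second part is an analogue of Coxeter's theorem \cite{Cox} on non-obtuse spherical polytopes. It also describes the links, and hence the local topology, of hyperbolic and Euclidean cone-manifolds with cone-angles $\le\pi$. For $n=3$, Theorems \ref{local} and \ref{global} remove the Seifert hypothesis from the spherical rigidity statements of \cite{W1} and \cite{W2}. (Homeomorphic pairs consisting of a $3$-manifold and a tame graph are combinatorially equivalent.)

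The bound $\pi$ is optimal in every dimension. For $\pi<\beta<2\pi$ there is a one-parameter family of spherical quadrilaterals with all four angles equal to $\beta/2$. The joins of their doubles with $\Sph^{n-3}$ form a non-trivial deformation on $S^n$ with all cone-angles equal to $\beta$. We do not give equations for the frontier of $A$, and we do not claim global rigidity for moderate cone-manifolds with angles beyond $\pi$.

The analytic part of the proof iterates the argument of \cite{W1} over the dimension, in the manner of \cite{Ch2}. The plan of increasing all cone-angles to $\pi$ and then applying a theorem of de Rham is that of \cite{W2}. The main new steps are the existence of deformations in Section \ref{deformation} and the stability theorem in Section \ref{limits}. The latter takes the place of the $3$-dimensional compactness and stability results of \cite{BLP}.

\section{Cone-manifolds}\label{conemanifolds}

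\begin{Def}
A \emph{spherical cone-$n$-manifold}, $n\ge1$, is a connected length space $C$ with a finite triangulation by spherical simplices such that every simplex lies in an $n$-simplex, every $(n-1)$-simplex lies in exactly two, and the links of simplices of codimension $\ge2$ are connected. Any such triangulation is called \emph{geodesic}.
\end{Def}

The smooth part $M$ is the set of points near which $C$ is isometric to $\Sph^n$. Its complement $\Sigma$ is a subcomplex of every geodesic triangulation. If $U\subset C$ is open and connected, then $U\cap M$ is connected and dense in $U$. Hence a local isometry defined on $U$ is determined by its restriction to any non-empty open subset.

Two geodesic triangulations have a common geodesic subdivision. A simplicial isomorphism is realized by a bi-Lipschitz map which is linear on the Euclidean cones over the simplices. In particular combinatorial equivalence is an equivalence relation.

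The \emph{link} $L_x$ of a point $x$ is its space of directions, a spherical cone-manifold of dimension $n-1$. A small ball about $x$ is isometric to a ball about a pole of the suspension $\Sph^0*L_x$, which we call the \emph{model} at $x$. We write points of a join $\Sph^j*L$ as pairs $(a,\xi)$, where $a\in\R^{j+1}$, $|a|\le1$, and where $\xi\in L$ is disregarded if $|a|=1$. The distance is given by
\begin{equation}\label{join}
\cos d\bigl((a,\xi),(b,\eta)\bigr)=\langle a,b\rangle+\sqrt{1-|a|^2}\sqrt{1-|b|^2}\,\cos d(\xi,\eta).
\end{equation}

A \emph{ridge} is a component of the set of points whose model is $\Sph^{n-2}*S^1_\alpha$, with $S^1_\alpha$ a circle of length $\alpha\ne2\pi$. A \emph{meridian} is a small loop around a ridge. The interior of every singular $(n-2)$-simplex lies in a ridge. The meridians of a given ridge are conjugate in $\pi_1M$ up to inversion.

Let $\CC_1$ consist of the circles of length $\le\pi$ or $2\pi$. Then links of members of $\CC_n$ lie in $\CC_{n-1}$. For $n\ge3$, links of moderate cone-manifolds are moderate. By the Gauss--Bonnet theorem and the uniqueness results of \cite{Tro} and \cite{LT}, the moderate surfaces are among
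\begin{equation}\label{list}
\Sph^2,\quad\RP^2,\quad\Sph^2(\alpha,\alpha),\quad\RP^2(\alpha),\quad\Sph^2(\alpha,\beta,\gamma).
\end{equation}
Here $\Sph^2(\alpha,\alpha)=\Sph^0*S^1_\alpha$, the surface $\RP^2(\alpha)$ is its quotient by a free involution, and $\Sph^2(\alpha,\beta,\gamma)$ is the double of a convex triangle. Each of them deforms analytically with the displayed parameters.

For $n\ge2$ the members of $\CC_n$ are Alexandrov spaces of curvature $\ge1$. We shall use Toponogov's theorem, the first variation formula, the Bishop--Gromov inequality, Gromov's precompactness theorem and the continuity of volume under Gromov--Hausdorff convergence; see \cite{BGP}.

The holonomy $\hol:\pi_1M\to\Or(n+1)$ defines an orthogonally flat bundle $\V$ with fiber $\R^{n+1}$, and $\E=\so(\V)$. For a flat bundle $\F$ and an open set $U\subset C$, let $\F(U)$ be the space of parallel sections over $U\cap M$. The developing map is a unit section $s$ of $\V$. Each $e\in\V(U)$ defines a continuous function $u_e=\langle e,s\rangle$ on $U$, with $|\nabla u_e|^2=|e|^2-u_e^2$ on $U\cap M$. On a join $\Sph^j*L$ we have $\V=\R^{j+1}\oplus\V_L$, and $u_e=\langle e,a\rangle$ for $e\in\R^{j+1}$.

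Let $U_\sigma$ be the open star of a simplex $\sigma$. If $\sigma\not\subset\Sigma$, then $U_\sigma$ is a contractible subset of $M$. Otherwise $U_\sigma\cap M$ is homotopy equivalent to the smooth part of $L_x$, for $x$ in the interior of $\sigma$, and the meridians correspond.

Finally, every open cover of $C$ has a subordinate partition of unity whose members are smooth on $M$ with bounded differential. To obtain one, normalize a finite family of radial bump functions supported in small balls.

\section{The Bochner technique}

\begin{Def}
Let $C\in\CC_n$. An orthogonally flat bundle $\F$ over $M$ is \emph{admissible} if, for every ridge of cone-angle $\alpha$, each eigenvalue of the holonomy along its meridian is $1$ or $e^{i\theta}$ with $\alpha\le\theta\le2\pi-\alpha$. For a circle of length $\alpha$ we impose this condition on its own holonomy.
\end{Def}

This is the condition of \cite[\S4.3]{W1}. It passes to links.

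\subsection{Spectral properties}

Let $D=d+d^t$ be the Hodge--Dirac operator on compactly supported $\F$-valued forms, with minimal and maximal extensions $D_{\min}$ and $D_{\max}$. We use the following result of separation of variables. It is proved in \cite[\S4.1 and Lemmas 4.13, 4.16]{W1}, following \cite{BS}. It is stated there for even forms; for odd forms one replaces $B$ by $-B$.

\begin{lemma}\label{cone}
Let $Z$ be a Riemannian $m$-manifold, possibly incomplete, with an orthogonally flat bundle. Put
$$
B=D_Z+\diag(c_0,\dots,c_m),\qquad c_p=(-1)^p(p-\tfrac m2).
$$
Suppose that $B$ is essentially selfadjoint, with discrete spectrum disjoint from $(-\frac12,\frac12)$. Give $(0,\varepsilon)\times Z$ the metric $dr^2+\sin^2(r)g_Z$, and let $\varphi(r)$ be a cut-off function equal to $1$ near $0$ and to $0$ near $\varepsilon$. Then $\varphi\cdot\dom D_{\max}\subset\dom D_{\min}$, and $\dom D_{\min}$ embeds compactly in $L^2$.
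\end{lemma}

Whenever $D$ is essentially selfadjoint, its closure $\overline D$ equals the selfadjoint extension $d_{\max}+d^t_{\min}$. If moreover the spectrum is discrete, then $d_{\max}$ has closed range and $H^*_{L^2}(M,\F)\cong\ker\overline D$; see \cite{Ch1}, \cite{BL} or \cite[\S3]{W1}. In that case $(\ker\overline D)^\perp$ is the orthogonal sum of planes spanned by a coexact eigenform $\phi$ of $\overline D^2$ and its differential $d\phi$.

\begin{prop}\label{spectral}
Let $C\in\CC_n$ and let $\F$ be admissible. Then $D$ is essentially selfadjoint with discrete spectrum, $\overline D^2\ge p(n-p)$ on $p$-forms, and all non-zero eigenvalues of $\overline D^2$ are $\ge1$. In particular $H^p_{L^2}(M,\F)=0$ for $0<p<n$.
\end{prop}

\begin{pf}
We use induction on $n$. On a circle of length $\alpha$ the eigenvalues of $\overline D^2$ are $(2\pi k-\theta)^2/\alpha^2$, where $k\in\Z$ and $e^{i\theta}$ is an eigenvalue of the holonomy. By admissibility these numbers are $0$ or $\ge1$.

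Let $n\ge2$, $x\in C$ and $m=n-1$, and let $Z$ be the smooth part of $L_x$. By induction $B$ is a bounded perturbation of an essentially selfadjoint operator with discrete spectrum. Harmonic forms on $Z$ occur only in degrees $0$ and $m$, where $B$ acts by $\pm m/2$. On the plane spanned by a coexact $p$-form of eigenvalue $\lambda\ge1$ and its differential, $B$ has the matrix
$$
\begin{pmatrix}c_p&\sqrt\lambda\\ \sqrt\lambda&c_{p+1}\end{pmatrix},
\quad\text{with eigenvalues}\quad
\frac{(-1)^{p+1}}2\pm\sqrt{\lambda+\Bigl(p-\frac{m-1}2\Bigr)^2}.
$$
All of these have absolute value $\ge\frac12$, so Lemma \ref{cone} applies near $x$. Multiplication by the members of a partition of unity as in Section \ref{conemanifolds} is bounded in the graph norm. Hence $D_{\min}=D_{\max}$ on $M$, and the domain embeds compactly in $L^2$.

For a compactly supported $p$-form the Weitzenb\"ock formula gives
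$$
\|D\omega\|^2=\|\nabla\omega\|^2+p(n-p)\|\omega\|^2,
$$
and the resulting lower bound passes to the closure. A non-zero eigenvalue occurs in two consecutive degrees. One of them lies strictly between $0$ and $n$, so the eigenvalue is $\ge n-1\ge1$.
\end{pf}

\begin{pf}[Proof of Theorem \ref{vanishing}]
Along a meridian of cone-angle $\alpha$, the holonomies of $\V$ and $\E$ have eigenvalues in $\{1,e^{\pm i\alpha}\}$. Transported to $C^*$, both bundles are therefore admissible. The $d_{\max}$-complex, which computes $L^2$-cohomology, is invariant under bi-Lipschitz homeomorphisms. Now apply Proposition \ref{spectral} to $C^*$.
\end{pf}

\subsection{Topological consequences}

A class in $H^1(M,\F)$ or $H^1(U_\sigma\cap M,\F)$ is called \emph{parabolic} if it restricts to zero on every meridian. We write $\check H^*(C,\F)$ for the \v Cech cohomology of the sheaf $U\mapsto\F(U)$ with respect to the cover by open vertex stars. Its $p$-cochains assign an element of $\F(U_\sigma)$ to each oriented $p$-simplex $\sigma$.

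\begin{prop}\label{topological}
Let $n\ge2$, $C\in\CC_n$, and let $\F$ be admissible.
\begin{enumerate}
\item Every parabolic class on $M$ or on some $U_\sigma\cap M$ is zero.
\item If $n\ge3$, then $\check H^2(C,\F)=0$.
\end{enumerate}
The same statements hold for the bundles $\V$ and $\E$ of a moderate cone-manifold.
\end{prop}

\begin{pf}
Let $(\varphi_v)$ be a partition of unity subordinate to the vertex stars, as in Section \ref{conemanifolds}.

1.\ The assertion on $U_\sigma\cap M$ is tautological for $n=2$. For $n>2$ it follows by induction from the assertion on $M$, applied to a link. Let the closed form $\omega$ represent a parabolic class on $M$. Then $\omega=df_v$ on $U_v\cap M$. The differences $f_w-f_v$ are parallel, hence bounded. On $U_w\cap M$ we have
$$
\omega-d\sum_v\varphi_vf_v=\sum_vd\varphi_v\,(f_w-f_v).
$$
So $\omega$ is cohomologous to a bounded closed form, which is exact by Proposition \ref{spectral}.

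2.\ Given a cocycle $c$, put $b_{uv}=\sum_w\varphi_wc_{wuv}$ and $a_u=\sum_w\varphi_w\,db_{wu}$. Then $\delta b=c$ and $\delta a=db$. The forms $a_u$ and $da_u$ are bounded, and the $da_u$ patch to a closed $2$-form on $M$. By Proposition \ref{spectral} this form equals $d\eta$ for a smooth $L^2$-form $\eta$. Thus $a_u-\eta$ is a closed $L^2$-form on $U_u\cap M$.

Its class is parabolic. Indeed, pairing with a parallel section defined around a point of a ridge gives a closed scalar $L^2$-form. The period of this form on the meridian must vanish, because $\int_0^\varepsilon dr/r=\infty$. Such periods detect all classes in $H^1(S^1,\F)$.

By the first part $a_u-\eta=df_u$. The cochain $b-\delta f$ is then parallel and has coboundary $c$.

Both statements are invariant under combinatorial equivalence, which gives the last assertion.
\end{pf}

\section{Deformation theory}\label{deformation}

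In this section $C$ is moderate and $n\ge3$. Write $\rot(P,\theta)$ for the rotation by $\theta$ in an oriented plane $P\subset\R^{n+1}$. The holonomy of a meridian $\mu$ of $R_i$ is $\rot(P_\mu,\alpha_i)$, where $P_\mu$ is the plane normal to the ridge, oriented by $\mu$. This orientation is what distinguishes the angles $\pi-\tau$ and $\pi+\tau$.

\subsection{Formal deformations}

Let $\m$ be the maximal ideal of $\R[[\tau_1,\dots,\tau_N]]$. Put $A_k=\R[[\tau]]/\m^{k+1}$ and $I_k=\m^k/\m^{k+1}$.

A \emph{deformation of order $k$} over an open set $U\subset C$ is a local system $\V_k$ of free $A_k$-modules on $U\cap M$, with a parallel symmetric bilinear form and an isometric identification $\V_k/\m\V_k=\V$. We require the following for each meridian $\mu\subset U$ of each $R_i$: its holonomy is the rotation by $\alpha_i+\tau_i$ in the first two vectors of some orthonormal basis, and these two vectors reduce to a positive basis of $P_\mu$.

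Isomorphisms of deformations are to be isometric and to reduce to the identity on $\V$. The automorphisms which are trivial modulo $I_k$ form the group $\E(U)\otimes I_k$.

\begin{lemma}\label{lifting}
Let $\V_k$ and $\V_k'$ be deformations of order $k\ge1$ over $U_\sigma$. Every isomorphism between their reductions to order $k-1$ lifts to an isomorphism $\V_k\to\V_k'$.
\end{lemma}

\begin{pf}
At a base point choose orthonormal bases which correspond modulo $I_k$. The holonomies satisfy $\rho'=(1+z)\rho$, where $z$ is a cocycle with values in $\so(n+1)\otimes I_k$. We have to show that $z$ is a coboundary. By Proposition \ref{topological} it is enough to do so on a meridian $\mu$.

The group $\SO(2)\times\Or(n-1)$ commutes with all rotations in the first coordinate plane. Hence the condition on meridians gives $\rho'(\mu)=g\rho(\mu)g^{-1}$ with $g$ orthogonal over $A_k$ and $g\equiv1$ modulo $\m$. Modulo $I_k$ the matrix $g$ commutes with $\rho(\mu)$. So it preserves the image and the kernel of $\rho(\mu)-1$, and it lies in the corresponding group $\SO(2)\times\SO(n-1)$ over $A_{k-1}$.

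Lift it to an element $h$ of this group over $A_k$. Then $h$ commutes with $\rho(\mu)$, and $gh^{-1}=1+y$ with $y\in\so(n+1)\otimes I_k$. Therefore $z(\mu)=y-\operatorname{Ad}(\hol\mu)\,y$.
\end{pf}

\subsection{The representation variety}

\begin{prop}\label{family}
There is an analytic family of representations $\rho_t:\pi_1M\to\Or(n+1)$, for $t$ near $\alpha$, such that $\rho_\alpha=\hol$ and $\rho_t(\mu_i)=\rot(P_i(t),t_i)$. Here $P_i(t)$ is analytic and $P_i(\alpha)=P_{\mu_i}$.
\end{prop}

\begin{pf}
We use induction on $n$. First, deformations of every order exist over each vertex star $U_v$. This is clear if $v$ is smooth. Otherwise every ridge of $L_v$ determines a ridge of $C$. We take the Taylor expansion of an analytic family for $L_v$ and add a trivial summand. For $n>3$ the family exists by induction. For $n=3$ it is provided by the list \eqref{list}, because the two cone-points of a link $\Sph^2(\alpha,\alpha)$ belong to the same ridge of $C$.

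Suppose that a deformation $\V_{k-1}$ over $C$ has been constructed. Choose deformations $\V_k^v$ over the stars $U_v$. By repeated use of Lemma \ref{lifting} we may identify their reductions with $\V_{k-1}|_{U_v}$. By the same lemma the resulting identifications over $U_u\cap U_v$ lift to isomorphisms $g_{uv}:\V_k^v\to\V_k^u$, with $g_{vu}=g_{uv}^{-1}$. On triple intersections
$$
g_{uv}g_{vw}g_{wu}=1+c_{uvw},
$$
and $c$ is a \v Cech $2$-cocycle with values in $\E\otimes I_k$. By Proposition \ref{topological} it is a coboundary. After correcting the $g_{uv}$ we can glue the $\V_k^v$ to a deformation $\V_k$ over $C$ which reduces to $\V_{k-1}$.

In the limit we obtain a representation over $\R[[\tau]]$. Fix a finite presentation of $\pi_1M$ whose generators include the $\mu_i$. Consider the system of analytic equations formed by the relations and by $\rho(\mu_i)=\rot(P_i,\alpha_i+\tau_i)$. Its unknowns are the images of the generators and the oriented planes $P_i$. We have found a formal power series solution in $\tau$. By Artin's theorem \cite{Art}, a system of real analytic equations with a formal solution has a convergent solution with the same constant term.
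\end{pf}

\begin{prop}\label{unique}
Every representation close to $\hol$ which sends the $\mu_i$ to rotations equals $g\rho_tg^{-1}$, with $g$ close to $1$ and a unique $t$ close to $\alpha$.
\end{prop}

\begin{pf}
A rotation close to $\hol(\mu_i)$ is uniquely of the form $\rot(P_i,t_i)$ with $(P_i,t_i)$ close to $(P_{\mu_i},\alpha_i)$. These pairs form a chart on the manifold of rotations, and $t_i$ is invariant under small conjugations.

Let $Y$ be the manifold of assignments of elements of $\Or(n+1)$ to the generators in which the $\mu_i$ receive rotations. Let $F$ be the map on $Y$ given by the relations, and put $\Phi(g,t)=g\rho_tg^{-1}\in Y$. Then $F\circ\Phi$ is constant.

A vector in $\ker dF$ at $\hol$ is a cocycle. After subtracting a combination of the $\partial\rho_t/\partial t_i$, it does not change the angles $t_i$. It is then parabolic, and so it is a coboundary by Proposition \ref{topological}. Thus $\ker dF=\im d\Phi$. In this situation Weil's lemma \cite[Lemma 1]{Weil} states that $\Phi$ maps every neighbourhood of $(1,\alpha)$ onto a neighbourhood of $\hol$ in the fiber of $F$.
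\end{pf}

\subsection{Local rigidity}

Let $\V_t$ be the flat bundle defined by $\rho_t$.

\begin{lemma}\label{invariants}
For each simplex $\sigma$, the spaces $\V_t(U_\sigma)$ form an analytic vector-bundle over a neighbourhood of $\alpha$.
\end{lemma}

\begin{pf}
Choose a finite presentation of $\pi_1(U_\sigma\cap M)$, with $l$ relations, whose generators include meridians of all singular $(n-2)$-simplices containing $\sigma$. Let $W_t$ be the space of maps from the generators to $\R^{n+1}$ which send each of these meridians $\mu$ into the plane $\im(\rho_t(\mu)-1)$. The $W_t$ form a vector-bundle. The coboundary map and the cocycle conditions define a complex
$$
\R^{n+1}\longrightarrow W_t\longrightarrow(\R^{n+1})^l,
$$
which is exact in the middle for $t=\alpha$ by Proposition \ref{topological}. Both ranks are lower semicontinuous and their sum is at most $\dim W_t$. Hence they are constant near $\alpha$. The kernel of the first map is $\V_t(U_\sigma)$.
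\end{pf}

\begin{pf}[Proof of Theorem \ref{local}]
The developed position of a vertex $v$ is a unit vector $e_v\in\V(U_v)$. By Lemma \ref{invariants} it extends to an analytic family of unit vectors $e_v(t)\in\V_t(U_v)$. Give the edge $uv$ the length $\arccos\langle e_u(t),e_v(t)\rangle$. This is well defined because $U_{uv}\cap M$ is connected. For $t$ near $\alpha$ all simplices remain non-degenerate, and we obtain a cone-manifold $C_t$.

Map each lifted simplex to the simplex spanned by the $e_v(t)$. This defines a $\rho_t$-equivariant map from the universal cover of $M$ to $\Sph^n$ which is isometric on simplices. Around a non-singular simplex the developed simplices form a complete simplicial fan when $t=\alpha$, and this is an open condition. So $M$ is smooth in $C_t$ and has holonomy $\rho_t$. Singular simplices remain singular, since their links vary continuously.

The cone-angle along a simplex in $R_i$ is continuous in $t$ and congruent to $t_i$ modulo $2\pi$, so it equals $t_i$. The last assertion of the theorem is Proposition \ref{unique}.
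\end{pf}

\section{Compactness and stability}\label{limits}

From now on all cone-manifolds have cone-angles $\le\pi$.

\subsection{Standard balls}

Let $C\in\CC_n$, $n\ge2$, and $x\in C$. The identification of a small ball about $x$ with a ball in the model extends to an injective local isometry $\exp_x$ on a largest open ball about the pole. We denote its radius by $\inj(x)\le\pi$. For $r\le\inj(x)$ the ball of radius $r$ is mapped onto $B(x,r)$, preserving the distance from the center. We call $B(x,r)$ a \emph{standard ball}.

For $y\ne x$ let $\Xi(y,x)\subset L_y$ be the set of initial directions of shortest segments from $y$ to $x$. The point $y$ is \emph{critical} for $x$ if every direction at $y$ makes an angle $\le\pi/2$ with some element of $\Xi(y,x)$. By Toponogov's theorem this implies
\begin{equation}\label{critical}
\cos d(x,q)\ge\cos d(x,y)\cos d(y,q)\qquad\text{for all }q\in C.
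\end{equation}
If $d(x,y)<\pi$, the converse follows from the first variation formula. A standard ball about $x$ contains no critical points for $x$.

We prove the next two statements together, by induction on $n$.

\begin{prop}\label{splitting}
Every $C\in\CC_n$ is a join $\Sph^j*L$ with $-1\le j\le n$, where $L$ is empty or is a member of $\CC_{n-j-1}$ of diameter $\le\pi/2$. Moreover $\V(C)=\R^{j+1}$.
\end{prop}

\begin{lemma}\label{klingenberg}
If $n\ge2$ and $\inj(x)<\pi$, then some point at distance $\inj(x)$ from $x$ is critical for $x$.
\end{lemma}

The lemma is a singular version of Klingenberg's lemma. The proposition is clear for $n=1$. Assume it in dimensions less than $n$, and apply it to the links. The model at a point $y$ is then a join $\Sph^j*L$ as in the proposition, with $y\in\Sph^j$ and $j=j(y)\ge0$. The parallel sections of $\V$ over any standard ball about $y$ form the space $\R^{j+1}$. Points of $\Sph^j$ have the same model as $y$, and all other points $z$ of the model have $j(z)>j$.

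For a direction $\xi\in L_y=\Sph^{j-1}*L$ let $\xi'\in T_y\Sph^j$ be its first component. Since $\diam L\le\pi/2$, formula \eqref{join} gives $\cos d(\xi,\eta)\ge\langle\xi',\eta'\rangle$. This is how the bound on the cone-angles enters. Taking $w=-\eta'/|\eta'|$, we obtain the following for every non-empty $\Xi\subset L_y$ and every $\delta\ge0$:
\begin{equation}\label{direction}
\begin{array}{l}
\text{if $\cos d(\xi,\eta)<-\delta$ for some $\eta$ and all $\xi\in\Xi$, then there is}\\
\text{a unit vector $w\in T_y\Sph^j$ with $\langle\xi',w\rangle>\delta$ for all $\xi\in\Xi$.}
\end{array}
\end{equation}

\begin{pf}[Proof of Lemma \ref{klingenberg}]
Put $r=\inj(x)$ and $d_x=d(x,\cdot)$. Let $e\in\V(B(x,r))$ be the unit section with $u_e=\cos d_x$. Suppose that no point at distance $r$ is critical.

We first extend $e$ across a given point $y$ at distance $r$. Choose $w$ by \eqref{direction}, with $\Xi=\Xi(y,x)$ and $\delta=0$. Let $\phi_t$ be the rotation of $\Sph^{j(y)}$ which moves $y$ along the great circle in direction $w$, extended to the model by the identity on $L$.

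Fix a small $\lambda>0$. For $z$ near $y$ let $q$ be the point at distance $\lambda$ from $z$ on a shortest segment to $x$. As $z\to y$, these points accumulate only on shortest segments from $y$ to $x$. By \eqref{join} and the choice of $w$, there is thus a $t_0>0$ such that $d(q,\phi_tz)$ is strictly decreasing on $[0,t_0]$ for all $z$ near $y$. Hence
$$
d_x(\phi_tz)\le d_x(q)+d(q,\phi_tz)<d_x(z)\qquad\text{for }0<t\le t_0.
$$
In particular $y'=\phi_{t_0}y$ lies in $B(x,r)$. Since $y'\in\Sph^{j(y)}$, the germ of $e$ at $y'$ extends to a parallel section $e_y$ over a standard ball about $y$. If $z\in B(x,r)$ is close to $y$, then the path $\phi_tz$ stays in both balls and ends close to $y'$. Therefore $e=e_y$ near $z$.

Thus $e_y$ agrees with $e$ on the whole part of $B(x,r)$ near $y$. By unique continuation the germs $e_y$ are compatible with each other. So $e$ extends to a neighbourhood $U$ of the closed ball. We may assume that $|u_e|<1$ on $U\setminus\{x\}$. Put $b=\arccos u_e$.

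In the model at any point $y\in U\setminus\{x\}$, the function $b$ is the distance from the point $e\in\Sph^{j(y)}$, and the model is a suspension with this point as a pole. Near $y$ the metric therefore has the form $db^2+\sin^2(b)g$, with $g$ independent of $b$. The radial lines define a local flow with $\dot b=1$. These local flows agree, since on $M$ they are the gradient flow of $b$.

Following this flow, we extend $\exp_x$ to a local isometry on a slightly larger ball. The extension is injective, because $b$ recovers the radius and flow lines do not merge. This contradicts the definition of $r$.
\end{pf}

\begin{pf}[Proof of Proposition \ref{splitting}]
Suppose first that $\diam C\le\pi/2$. We claim that $\V(C)=0$. Let $e\in\V(C)$ be a unit section. In the model at any point we have $u_e=\langle e,a\rangle$, so the maximum of $u_e$ is $1$ and the minimum is $-1$. Since $\arccos u_e$ is $1$-Lipschitz, $\diam C=\pi$, a contradiction.

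Now let $d(p,q)=\ell=\diam C>\pi/2$. As in \cite{GS}, the only critical point for $p$ is $q$. Indeed, if $y\ne q$ is critical, then \eqref{critical} gives $\cos d(p,y)\cos d(y,q)\le\cos\ell<0$. One factor lies in $(0,1)$, so the other is less than $\cos\ell$, which is impossible.

By Lemma \ref{klingenberg} we get $\inj(p)=\ell$. Every point at distance $\ell$ from $p$ is critical and hence equals $q$. The shell $\{\ell-\delta<d_p<\ell\}$ therefore lies in $B(q,\delta)$ and has volume $O(\delta^n)$. If $\ell<\pi$, then its volume is at least a constant times $\delta$. So $\ell=\pi$ and $C=\Sph^0*L_p$. We conclude by applying the induction hypothesis to $L_p$.
\end{pf}

\begin{rem}\label{sameridges}
We have $j(y)+1=\dim\V(U_\sigma)$ for $y$ in the interior of $\sigma$, and the ridges are the components of $\{j=n-2\}$. By Lemma \ref{invariants}, the cone-manifolds $C_t$ with $t\in(0,\pi]^N$ near $\alpha$ have the same ridges as $C$.
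\end{rem}

\subsection{The size of standard balls}

The next lemma is a form of the estimate of Grove and Petersen \cite{GP}; compare \cite{PP}. We include a proof.

\begin{lemma}\label{mutual}
For $n\ge2$ and $v>0$ there is an $\varepsilon\in(0,\frac12)$ with the following property. Let $C\in\CC_n$ have volume $\ge v$, and let $y$ be critical for $z$ with $d(y,z)<\varepsilon^2$. Then there is an $\eta\in L_z$ with $\cos d(\xi,\eta)<-\varepsilon$ for all $\xi\in\Xi(z,y)$.
\end{lemma}

\begin{pf}
Put $\Xi=\Xi(z,y)$ and $\ell=d(y,z)$, and suppose that $\cos d(\Xi,\eta)\ge-\varepsilon$ for all $\eta$. Let $q$ satisfy $\varepsilon\le b=d(z,q)<\pi$, and let $\eta\in\Xi(z,q)$. By \eqref{critical} and Toponogov's theorem,
$$
\cos b\ge\cos\ell\,\bigl(\cos\ell\cos b+\sin\ell\sin b\cos d(\Xi,\eta)\bigr).
$$
Hence $\cos d(\Xi,\eta)\le\tan\ell\cot b\le\varepsilon$. So $\eta$ lies in the set
$$
S=\{|d(\Xi,\cdot)-\pi/2|\le2\varepsilon\}\subset L_z,
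$$
and volume comparison gives $\vol C\le c_n(\varepsilon^n+\vol S)$.

For $8\varepsilon\le\lambda\le\frac12$ choose a maximal $4\lambda$-separated subset of $S$, and move each of its points a distance $\lambda$ towards $\Xi$. The balls of radius $\lambda/2$ about the new points are disjoint and lie in the shell
$$
\{\pi/2-2\lambda<d(\Xi,\cdot)<\pi/2-\lambda/4\}.
$$
The concentric balls of radius $5\lambda$ cover $S$. By Bishop--Gromov the shell has volume $\ge10^{1-n}\vol S$. The shells with $\lambda=8^{-i}$ are disjoint, so $\vol S\le c_n'/|\log\varepsilon|$. For small $\varepsilon$ this contradicts $\vol C\ge v$.
\end{pf}

\begin{lemma}\label{deeper}
Let $C$ and $\varepsilon$ be as in Lemma \ref{mutual}. If $\inj(x)<\varepsilon^2$, then there is a point $x'$ with $j(x')<j(x)$ and $d(x,x')\le2\inj(x)/\varepsilon$.
\end{lemma}

\begin{pf}
Suppose not, and put $j=j(x)$. The set $K$ of points $z$ with $j(z)\le j$ and $d(x,z)\le2\inj(x)/\varepsilon$ is compact, and $j(z)=j$ on $K$. Near each of its points $K$ is contained in the sphere $\Sph^j$ of the model. Along this sphere $\inj(z')\ge\inj(z)-d(z,z')$. So the function
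$$
z\longmapsto\inj(z)+\tfrac\varepsilon2\,d(x,z)
$$
is lower semicontinuous on $K$ and attains its minimum at some point $z$. Comparison with $x$ shows that $r=\inj(z)<\varepsilon^2$ and $d(x,z)<2\inj(x)/\varepsilon$.

By Lemma \ref{klingenberg} there is a critical point $y$ for $z$ at distance $r$. By Lemma \ref{mutual} and \eqref{direction} there is a unit vector $w\in T_z\Sph^j$ with $\langle\xi',w\rangle>\varepsilon$ for all $\xi\in\Xi(z,y)$. Let $z_t\in K$ be the point at a small distance $t$ from $z$ in direction $w$.

In the model, consider the radial segments of length $r$ which start at $z$ in the directions $\xi\in\Xi(z,y)$. Their endpoints have distance at most $r-\varepsilon t+O(t^2)$ from $z_t$. So the segments lie in the convex ball $B'$ of radius $r-3\varepsilon t/4$ about $z_t$.

Suppose that $\inj(z_t)\ge r-3\varepsilon t/4$. Then $B'$ embeds in $C$ by a local isometry which agrees with $\exp_z$ on their common, convex domain. All our segments are mapped to segments ending at $y$, so by injectivity there is only one. It extends beyond $y$ as a local geodesic, and $y$ is not critical. This contradiction shows that $\inj(z_t)<r-3\varepsilon t/4$, which contradicts the minimality of $z$.
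\end{pf}

\subsection{Limits}

For a Gromov--Hausdorff convergent sequence we fix approximations, so that convergence of points and maps makes sense. Together with Gromov's precompactness theorem, the following proposition gives the first half of Theorem \ref{stability}.

\begin{prop}\label{limit}
Let $n\ge2$, and let $X_k\in\CC_n$ have volume $\ge v$ and converge to a compact space $X$. Then $X\in\CC_n$. Moreover, for $x\in X$ and $r<\inj(x)$ there are points $x_k\to x$ with $\inj(x_k)>r$ and $j(x_k)=j(x)$ for all large $k$.
\end{prop}

\begin{pf}
We use induction on $n$; compactness for circles is obvious. Given $x$, choose $x_k\to x$. If $\inj(x_k)\to0$ along a subsequence, Lemma \ref{deeper} replaces $x_k$ by points which still converge to $x$ and have smaller $j$. This can happen at most $n$ times. So along a subsequence we may assume that $\inj(x_k)$ has a positive limit $r_\infty$ and that $j(x_k)=j$ is constant.

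The links $L_{x_k}$ have volume bounded below, since $\vol X_k\le\vol(\Sph^0*L_{x_k})$. By induction they subconverge to a member of $\CC_{n-1}$. A ball about $x$ is therefore isometric to a ball in the spherical cone over this limit.

A compact length space in which every point has such a conical neighbourhood has a finite triangulation by spherical simplices \cite[Thm.~1.1 and Final remarks]{LP}. The local models show that $X\in\CC_n$.

The model at $x_k$ is $\Sph^j*L_k$ with $\diam L_k\le\pi/2$. This bound passes to the limit, so $j(x)=j$. If $r_\infty<\inj(x)$, then the critical points given by Lemma \ref{klingenberg} subconverge to a point at distance $r_\infty$ from $x$ which satisfies \eqref{critical}. This is impossible in a standard ball. Thus $r_\infty\ge\inj(x)$. The argument applies to every subsequence, which proves the last assertion.
\end{pf}

The next proposition completes the proof of Theorem \ref{stability}.

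\begin{prop}\label{stable}
Let $n\ge3$ and let $X_k\in\CC_n$ converge to $C\in\CC_n$. Then for large $k$ there are $t_k\to\alpha$ and isometries $C_{t_k}\to X_k$ which converge to the identity of $C$.
\end{prop}

\begin{pf}
The volumes converge, so Proposition \ref{limit} applies.

\emph{Step 1: the smooth part.} Every point of $M$ has a neighbourhood which is a limit of smooth round balls in the $X_k$. Patching these charts in the usual way, we obtain embeddings of any given compact subset of $M$ into the smooth parts of the $X_k$, for large $k$. They converge to the inclusion, and the induced metrics and developing maps converge to those of $M$. Using a compact core of $M$, we obtain holonomy representations $\hol_k:\pi_1M\to\Or(n+1)$ which converge to $\hol$.

Apply Proposition \ref{limit} at a point of $R_i$. It shows that $\mu_i$ is mapped to a meridian of a ridge of $X_k$ whose cone-angle $t_{k,i}\le\pi$ tends to $\alpha_i$. The oriented normal planes converge as well. By Proposition \ref{unique}, after changing the developing maps by elements tending to $1$, we have $\hol_k=\rho_{t_k}$.

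Put $Y_k=C_{t_k}\in\CC_n$. We identify $Y_k$ with $C$ by the simplicial map, whose bi-Lipschitz constant tends to $1$. The developing maps of $Y_k$ and $X_k$ have the same holonomy and the same limit. Sending a point to the nearby point with the same developed image therefore defines local isometries $\psi_k$ from $Y_k$ to $X_k$. They are defined on any given compact subset of $M$ for large $k$, and they converge to the inclusion.

\emph{Step 2: the singular locus.} Call $x\in C$ \emph{good} if, for large $k$, the $\psi_k$ extend to local isometries on a fixed connected neighbourhood of $x$ and still converge to the inclusion there. By unique continuation such extensions patch together, for large $k$, near any compact set of good points. Smooth points are good. We show that all points are good by descending induction on $j=j(x)$.

Let the model at $x$ be $\Sph^j*L$, with $L$ non-empty, and fix a small $r<\inj(x)$. Proposition \ref{limit} gives standard balls $B(y_k,r)\subset Y_k$ and $B(x_k,r)\subset X_k$ which converge to $B(x,r)$. Their models are $\Sph^j*L_k'$ and $\Sph^j*L_k$, where $L_k'$ and $L_k$ converge to $L$. After orthogonal changes of coordinates, the $\R^{j+1}$-valued coordinates $a_k'$ and $a_k$ on these balls converge to the coordinate $a$ on $B(x,r)$.

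Choose a small open ball $\Omega\subset\{|a|<1\}$ such that $\overline\Omega\times L\subset B(x,r/2)$. All points of $B(x,r)\setminus\Sph^j$ are good by induction. So for large $k$ the map $\psi_k$ is defined on $\Omega\times L_k'$ and takes values in $B(x_k,r)$.

By Proposition \ref{splitting}, the parallel sections of $\V$ over each of these two sets form the space $\R^{j+1}$. Pull-back by $\psi_k$ identifies the two spaces isometrically. Hence
$$
a_k\circ\psi_k=T_k\,a_k'\qquad\text{with }T_k\in\Or(j+1),
$$
and $T_k\to1$ because $\psi_k$ converges to the inclusion.

The gradients of the components of $a_k'$ span the tangent spaces of the slices $\Omega\times\{\xi\}$ at smooth points, and the same holds for $a_k$. So $\psi_k$ maps slices into slices. It therefore has the form $(a,\xi)\mapsto(T_ka,f_k\xi)$ for a local isometry $f_k:L_k'\to L_k$. This is a covering whose degree $\vol L_k'/\vol L_k$ tends to $1$. Thus $f_k$ is an isometry for large $k$.

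The isometry $T_k*f_k$ of the models extends $\psi_k$ to $B(y_k,r/2)$. Any limit of these extensions is the identity on an open set, hence everywhere. So $x$ is good.

We obtain local isometries $\psi_k:Y_k\to X_k$ defined on all of $Y_k$. They are coverings, and they have degree $1$ for large $k$ because the volumes have the same limit.
\end{pf}

\section{Global rigidity}

Let $n\ge3$. We number the ridges and write $\cong$ for an isometry which preserves the numbering. By Remark \ref{sameridges} a numbering for $C$ induces one for $C_t$.

\subsection{Increasing the cone-angles}

The isometries in Proposition \ref{stable} converge to the identity. If the $X_k$ are given by varying edge lengths on a fixed triangulation of $C$, with the same ridges, these isometries therefore preserve the numbering and the cone-angles. This has two consequences for parameters in $(0,\pi]^N$. Up to $\cong$, the germ of the family $C_t$ is independent of all choices. Moreover, if $t$ is near $\alpha$, then $(C_t)_{t'}\cong C_{t'}$ for all $t'$ near $t$.

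Let $\alpha(s)$, $s\in J$, be a segment in $(0,\pi]^N$. A \emph{lift} of it is a family $C(s)\in\CC_n$ with cone-angles $\alpha(s)$ such that, for each $s_0\in J$,
$$
C(s)\cong C(s_0)_{\alpha(s)}\qquad\text{for $s$ near $s_0$.}
$$
By the preceding paragraph lifts exist locally through every point. The combinatorial type, with its numbering, is constant along a lift.

\begin{prop}\label{paths}
Two lifts of a segment which are isomorphic under $\cong$ at one parameter are isomorphic at all parameters. If $C\in\CC_n$ has cone-angles $\alpha$ and $\alpha_i\le\beta_i\le\pi$ for all $i$, then the segment from $\alpha$ to $\beta$ has a lift starting at $C$. The volume is non-decreasing along this lift.
\end{prop}

\begin{pf}
The set of parameters where two lifts agree is open by definition, and closed by the Arzel\`a--Ascoli theorem. This proves the first assertion.

For the second, suppose that a lift is given on $[0,s_0)$. Schl\"afli's formula, summed over the simplices, reads
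$$
\frac d{ds}\vol C(s)=\frac1{n-1}\sum_{i=1}^N\vol_{n-2}(R_i)\,(\beta_i-\alpha_i)\ge0.
$$
By Theorem \ref{stability} there are $s_k\to s_0$ such that $C(s_k)$ converges to some $X\in\CC_n$ and is isometric to $X_{t_k}$. Along a subsequence these isometries induce a fixed numbering of the ridges of $X$. Then $t_k=\alpha(s_k)$, so $X$ has cone-angles $\alpha(s_0)$. The family $X_{\alpha(s)}$ is a lift near $s_0$ which agrees with the given one at $s_k$. By the first assertion it extends the given lift to a neighbourhood of $s_0$ in the segment.
\end{pf}

\subsection{Cone-angles equal to $\pi$}

If all cone-angles of $C\in\CC_n$ equal $\pi$, then $C=\Sph^n/\Gamma$ for a finite group $\Gamma\subset\Or(n+1)$. Indeed, by induction on the dimension all links are such quotients. So $C$ is a closed spherical orbifold, and these are developable \cite[Ch.~13]{Thu}. The group $\Gamma$ contains no reflections, and all its rotations have order $2$. Conversely, every such group defines a member of $\CC_n$ with all cone-angles $\pi$.

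\begin{lemma}\label{classes}
For such a group $\Gamma$, the ridges of $\Sph^n/\Gamma$ correspond bijectively to the conjugacy classes of rotations in $\Gamma$.
\end{lemma}

\begin{pf}
The points of the ridges are the images of the points whose stabilizer is generated by one rotation $\gamma$. For given $\gamma$ these points form the complement of finitely many great subspheres in the connected fixed sphere $\Sph^{n-2}$ of $\gamma$. It suffices to show that two components adjacent along a wall are equivalent under $\Gamma$.

The stabilizer $H$ of a generic point of the wall is a subgroup of $\Or(3)$ which strictly contains $\langle\gamma\rangle$. We need an element of $H$ which reverses the axis of $\gamma$. All non-trivial elements of $H\cap\SO(3)$ have order $2$, so this group is $\Z_2\times\Z_2$ or $\langle\gamma\rangle$. In the first case another rotation reverses the axis. In the second case any element of $H\setminus\langle\gamma\rangle$ preserves the axis and has determinant $-1$. It reverses the axis because it is not a reflection.
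\end{pf}

We use de Rham's theorem in its piecewise linear form \cite{dR}, \cite{Rot}: \emph{two orthogonal representations of a finite group whose unit spheres are equivariantly PL homeomorphic are orthogonally equivalent.} The statement is false for arbitrary homeomorphisms \cite{CS}, which is why we work with combinatorial types.

\begin{prop}\label{orbifolds}
Let $f:\Sph^n/\Gamma\to\Sph^n/\Gamma'$ be a combinatorial equivalence, where all cone-angles equal $\pi$. Then $f$ maps ridges to ridges, and some element of $\Or(n+1)$ conjugates $\Gamma$ to $\Gamma'$ and induces the same bijection of ridges.
\end{prop}

\begin{pf}
The preimage of $M$ in $\Sph^n$ is the complement of finitely many great subspheres of codimension $\ge2$. Its fundamental group is normally generated by the loops around those of codimension $2$. Thus $\Gamma$ is the quotient of $\pi_1M$ by the squares of the meridians, and likewise for $\Gamma'$.

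Since $f$ maps meridians to meridians, it induces an isomorphism $f_*:\Gamma\to\Gamma'$ and lifts to an equivariant homeomorphism between the preimages of the smooth parts. The triangulations lift to invariant geodesic triangulations of $\Sph^n$. The lifted map extends by completion to an equivariant simplicial isomorphism between them.

By de Rham's theorem there is an $h\in\Or(n+1)$ with $h\gamma h^{-1}=f_*(\gamma)$ for all $\gamma\in\Gamma$. The ridge containing a singular $(n-2)$-simplex corresponds, under Lemma \ref{classes}, to the conjugacy class of its meridian. Hence $f$ and $h$ act on the ridges in the same way.
\end{pf}

\subsection{Proofs of the main results}

\begin{pf}[Proof of Theorem \ref{global}]
By Proposition \ref{paths} we can deform $C$ and $C'$ along the straight segments to $(\pi,\dots,\pi)$. The given equivalence induces a combinatorial equivalence between the two resulting orbifolds. By Proposition \ref{orbifolds} it maps ridges to ridges, and the orbifolds are isometric by a map which induces the same bijection. Number the ridges accordingly. Since the cone-angles of $C$ and $C'$ agree, we have two lifts of the same segment, and they agree at its endpoint. By Proposition \ref{paths}, $C\cong C'$.
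\end{pf}

\begin{pf}[Proof of Theorem \ref{classification}]
By Propositions \ref{paths} and \ref{orbifolds}, every combinatorial equivalence between members of $\CC_n$ maps ridges to ridges, so $A$ is well defined. By Theorem \ref{global} the volume is a function on $A$. The set $A$ is open by Theorem \ref{local}. Proposition \ref{paths} shows that $A$ is closed under increasing the angles and that the volume is monotone.

By Theorem \ref{stability}, a sequence of structures of the given type with volume $\ge v$ has a subsequence of the form $X_{t_k}$ which converges to some $X\in\CC_n$. Then $X$ has the same type, and the cone-angles and volumes converge to those of $X$. So $\{\vol\ge v\}$ is compact.

Finally, every combinatorial type contains an orbifold $\Sph^n/\Gamma$ with all cone-angles $\pi$ by Proposition \ref{paths}. The type determines $\Gamma$ up to conjugacy by Proposition \ref{orbifolds}.
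\end{pf}

\end{document}
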